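\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ex}{\mathbb E}
\newcommand{\eps}{\epsilon}

\title{Orienteering with Time Windows is Hard to Approximate in the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In orienteering with time windows, the input is a root and $n$ requests, each consisting of a point and a time interval. The goal is a unit-speed route from the root that visits as many points as possible during their intervals. Without windows, the problem has a Polynomial-Time Approximation Scheme (PTAS) in every Euclidean space of fixed dimension, and Chen and Har-Peled (2008) asked whether this extends to time windows. We show that not even a constant factor is possible, already in the plane. Every constant-factor approximation is NP-hard, and under the Exponential Time Hypothesis no polynomial-time algorithm achieves ratio $o(\sqrt{\log n}/\log\log n)$.

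The lower bound persists when the algorithm may stretch every window by a factor $\log n$ and use a faster vehicle. Under the same hypothesis, serving a constant fraction of the unit-speed optimum requires speed $\Omega(\log n/(\log\log n)^2)$. This is nearly tight: in every metric space, we serve a $(1-\eps)$-fraction of the optimum in polynomial time at speed $O(\eps^{-1}\log n)$.
\end{abstract}

\section{Introduction}

In the \emph{orienteering} problem, a vehicle with a limited travel budget tries to visit as many sites as possible. In delivery and repair applications, a site is usually available only during a prescribed interval of time. This leads to \emph{orienteering with time windows}, also called the traveling repairman problem or prize-collecting TSP with time windows. The input is a root $s$ and $n$ requests, each made of a point and a window. The vehicle leaves $s$ at time $0$, moves at speed at most $1$, and serves a request by being at its point at some moment of its window. The goal is to maximize the number of served requests.

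We study this problem in Euclidean space, where the version without windows is well understood. Arkin, Mitchell and Narasimhan~\cite{AMN98} gave a constant-factor approximation in the plane. Chen and Har-Peled~\cite{CH08} gave a PTAS in every fixed dimension, building on the methods of Arora~\cite{Arora98} and Mitchell~\cite{Mitchell99}, and Gottlieb, Krauthgamer and Rika~\cite{GKR20} made it considerably faster. Even individual deadlines are compatible with an approximation scheme. Ren and Salavatipour~\cite{RS25} gave one that runs in quasi-polynomial time in doubling metrics with integer distances and quasi-polynomial aspect ratio.

Chen and Har-Peled asked whether their scheme extends to time windows. The published approximation ratios for this problem in the plane are those for general metrics. They are $O(\log^2 n)$, due to Bansal et al.~\cite{BBCM04}, and $O(\log n)$ when window lengths are polynomially related, due to Chekuri, Korula and P\'al~\cite{CKP12}. As far as we know, the published lower bounds are NP-hardness, which holds already on a line~\cite{Tsi92}, and APX-hardness in general metrics~\cite{BCKLMM07}. These leave room for a PTAS in the plane.

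We answer the question negatively, by proving a polylogarithmic lower bound in the plane. The hardness does not come from delicate timing. It survives the two standard ways of helping an algorithm, namely a faster vehicle~\cite{FW09,FW11} and longer windows~\cite{GJMZ16}.

\subsection{Our Results}

Let $\OPT$ be the largest number of requests that can be served at unit speed. For $\alpha,\sigma\ge1$, an \emph{$(\alpha,\sigma)$-approximation algorithm} returns a route of speed at most $\sigma$ that serves at least $\OPT/\alpha$ requests. The case $\sigma=1$ is the usual notion of approximation. Our main result is the following.

\begin{theorem}\label{thm:main}
Consider orienteering with time windows in the Euclidean plane.
\begin{enumerate}
\item[(i)] For all constants $\alpha,\sigma\ge1$, there is no polynomial-time $(\alpha,\sigma)$-approximation algorithm, unless $\mathrm{P}=\mathrm{NP}$.
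\item[(ii)] For every fixed $\eps\in(0,1)$, there is no quasi-polynomial-time $(\alpha,\sigma)$-approximation algorithm with $\alpha^2\sigma\le\log^{1-\eps}n$, unless $\mathrm{NP}$ has quasi-polynomial-time algorithms.
\item[(iii)] For some constant $c>0$, there is no polynomial-time $(\alpha,\sigma)$-approximation algorithm with $\alpha^2\sigma\le c\log n/(\log\log n)^2$, unless the Exponential Time Hypothesis (ETH) fails.
\end{enumerate}
All three statements hold even if coordinates and window endpoints are integers in $[0,O(n)]$, and the algorithm may extend each window on both sides by $\log n$ times its length.
\end{theorem}

The same proof applies to every $\ell_p$-norm and to unweighted grid graphs, hence also to planar graphs and doubling metrics. Our second result shows that the bound on the speed is nearly optimal.

\begin{theorem}\label{thm:alg}
In every metric space and for every $\eps\in(0,1)$, one can compute, in time polynomial in the input size and in $1/\eps$, a route of speed $O(\eps^{-1}\log n)$ that serves at least $(1-\eps)\OPT$ requests. Moreover, for $168\le\sigma\le\log n$ there is a polynomial-time $(O(\sigma^{-1}\log n),\sigma)$-approximation algorithm.
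\end{theorem}

Thus, under ETH, the speed needed for a constant-factor approximation in the plane is $\log n$, up to a factor $O((\log\log n)^2)$. For smaller speeds our two theorems do not match. In particular, at unit speed we do not close the gap between our lower bound and the ratio $O(\log n)$ that~\cite{CKP12} achieves on our instances.

The reduction requests the same points at $h$ different time scales. In a yes-instance, every visit serves a request at all $h$ scales. In a no-instance, a route that complies with $g$ consecutive scales must keep returning to places it has already seen, and reaches only an $O(1/g)$-fraction of the requests at the scale above them. Balancing over $g$ gives a gap of order $\sqrt h$ (Theorem~\ref{thm:gap}).

Several ingredients are borrowed. The set system in Section~\ref{sec:one} is that of Lund and Yannakakis~\cite{LY94}. Analyzing such systems through nonlinear functions of the coverage count is familiar from work on concave coverage~\cite{BFF21}. Composing a covering problem recursively, so that coverage dies out like a critical branching process, is the idea behind the lower bounds for group Steiner tree of Halperin et al.~\cite{HKKSW07} and Halperin and Krauthgamer~\cite{HK03}. In those constructions a tree dictates which choices are available, and a group is an arbitrary set of leaves. Here the vehicle moves freely, a request is a single point, and there are only two dimensions. The work is to make time and distance enforce the recursive structure.

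\subsection{Related Work}

Bar-Yehuda, Even and Shahar~\cite{BES05} gave an $O(\log n)$-approximation for time windows on a line. Gao et al.~\cite{GJMZ16} matched the optimum on a line by stretching the windows slightly, in time quasi-polynomial in $n$ and the longest window length. Theorem~\ref{thm:main} rules out a planar analogue. In general metrics, constant factors are known for a bounded number of distinct windows~\cite{CK04} and for windows of nearly equal length~\cite{FW12}. For deadlines alone, a constant factor is known in time quasi-polynomial in $n$ and the diameter~\cite{FS21}. Chekuri and P\'al~\cite{CP05} obtained a logarithmic ratio for arbitrary windows in quasi-polynomial time. Frederickson and Wittman~\cite{FW09,FW11} studied the benefit of speed when all window lengths are within a factor of two.

\section{Preliminaries}\label{sec:prelims}

\paragraph{Notation.}
A \emph{request} is a point together with a closed interval of positive length in $[0,\infty)$. Several requests may share a point; Section~\ref{sec:hard} explains how to avoid this. A \emph{route of speed $\sigma$} is a $\sigma$-Lipschitz map $\pi:[0,\infty)\to\R^d$ with $\pi(0)=s$. In a finite metric space, it is a sequence of timed stops that obeys the same speed limit. A travel budget needs no separate treatment, since it can be imposed by truncating the windows. The \emph{$\lambda$-stretch} of an interval $I$ is obtained by extending $I$ on both sides by $\lambda|I|$. We write $x_+=\max\{x,0\}$, and logarithms are to base $2$.

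\paragraph{Label cover.}
An instance of label cover is a bipartite multigraph on $V=V_1\cup V_2$, with edge set $E$ and no isolated vertices, together with a map $\psi_e:\Z_R\to\Z_R$ for each $e\in E$. A labeling $\Lambda:V\to\Z_R$ \emph{satisfies} an edge $e=(v_1,v_2)$ if $\psi_e(\Lambda(v_1))=\Lambda(v_2)$. We use the PCP theorem and parallel repetition in the following standard form.

\begin{theorem}[\cite{ALMSS98,Raz98}]\label{thm:lc}
Given a 3SAT formula $\varphi$ with $m\ge2$ clauses and $\delta\in(0,1/2]$, one can construct in time $m^{O(\log(1/\delta))}$ a label cover instance with $|E|,R\le m^{O(\log(1/\delta))}$ such that the following holds. If $\varphi$ is satisfiable, some labeling satisfies all edges. Otherwise, every labeling satisfies at most a $\delta$-fraction of the edges.
\end{theorem}

ETH implies that 3SAT cannot be solved in time $2^{o(m)}$~\cite{IPZ01}.

\paragraph{Algorithms.}
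Given a finite metric space, a root and an integer $k$, the rooted $k$-MST problem asks for a shortest tree that contains the root and spans at least $k$ points. Garg~\cite{Garg05} gave a polynomial-time $2$-approximation, which we use in Section~\ref{sec:alg}.

\section{A gap reduction in the plane}\label{sec:gap}

This section proves the following theorem, from which Theorem~\ref{thm:main} is derived in Section~\ref{sec:hard}.

\begin{theorem}\label{thm:gap}
Given a 3SAT formula $\varphi$ with $m\ge2$ clauses and an integer $h\ge2$, one can construct in time $m^{O(h\log h)}$ a number $W$ and an instance of orienteering with time windows in $\R^2$. The instance has $n$ requests, where $2^h\le n\le m^{O(h\log h)}$, all its coordinates and times are integers in $[0,O(n)]$, and the following holds.
\begin{itemize}
\item If $\varphi$ is satisfiable, then $\OPT\ge W$.
\item Otherwise, for every $1\le\sigma\le h$, every route of speed $\sigma$ serves at most $49\sqrt{\sigma/h}\cdot W$ requests, even if each window is replaced by its $m$-stretch.
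\end{itemize}
\end{theorem}

We first describe a single level as a purely combinatorial object, and then compose $h$ levels and place them in the plane.

The intuition is as follows. Every point lies on a short horizontal \emph{street}. Streets are packed so closely that moving between neighbors is almost free, whereas collecting a street takes time proportional to its length. This is the only use of the second dimension. The streets are grouped into a hierarchy of regions, and time is divided into a hierarchy of windows. Inside a region there are several \emph{sites}, which are too far apart for the vehicle to visit two of them in one \emph{round}. The choice of site determines which subregions carry requests with shorter windows during that round. A satisfying assignment yields choices that lead to every subregion exactly once. Without one, any collection of choices leads to some subregions too often and to others too rarely, and this unevenness accumulates from level to level.

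\subsection{A single level}\label{sec:one}

Apply Theorem~\ref{thm:lc} with $\delta=h^{-4}$. Encode the labels as distinct vectors in $\mathbb F_2^{\lceil\log R\rceil}$, and let $\mathcal A$ be the set of affine functions on this space, so $2\le|\mathcal A|\le4R$. For a uniformly random $z\in\mathcal A$, the bits $z(\ell)$, $\ell\in\Z_R$, are uniform and pairwise independent, and $1-z$ has the same distribution as $z$. Let $U=E\times\mathcal A$, and for $v\in V$ and $\ell\in\Z_R$ define
\[
S(v,\ell)=
\begin{cases}
\{(e,z)\in U: v\in e,\ z(\psi_e(\ell))=0\}&\text{if }v\in V_1,\\
\{(e,z)\in U: v\in e,\ z(\ell)=1\}&\text{if }v\in V_2.
\end{cases}
\]
The size $s_v=\deg(v)|\mathcal A|/2$ of this set does not depend on $\ell$. We have $\sum_v s_v=|U|$, and in particular $|V|\le|U|$. If $\Lambda$ satisfies all edges, then the sets $S(v,\Lambda(v))$, $v\in V$, partition $U$. Fix an order on $U$, and set
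\[
Q=3hR|U|,\qquad L=20mh^2Q,\qquad N=RL|U|.
\]

\paragraph{Cells, steps and plans.}
A \emph{cell} is a triple $(x,\rho,u)\in\Z_R\times[L]\times U$. We call $x$ its \emph{site} and $\rho$ its \emph{copy}. Thus every site holds $L$ copies of $U$, and there are $N$ cells.

Time is organized into \emph{phases} $(v,i)\in V\times\Z_R$, taken in a fixed order. Phase $(v,i)$ consists of the \emph{rounds} $(v,i,\rho)$ for $\rho=1,\ldots,L$, in this order. Round $(v,i,\rho)$ consists of the \emph{steps} $(v,i,\rho,k)$ for $k=1,\ldots,s_v$. There are $N$ steps in total. Each step \emph{points} to one cell in every site: at site $x$, step $(v,i,\rho,k)$ points to $(x,\rho,u)$, where $u$ is the $k$-th element of $S(v,i+x)$.

A \emph{plan} assigns a site to every round. It maps each step to the cell that this step points to at the assigned site. To measure how unevenly plans hit the cells, we use the convex functions
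\[
f_a(x)=(1-x/a)_+^2\qquad(x\ge0,\ a\ge1).
\]
They take values in $[0,1]$, and on nonnegative integers $f_1$ is the indicator of $0$.

\begin{lemma}\label{lem:level}
\begin{enumerate}
\item[(a)] If $\varphi$ is satisfiable, some plan is constant on each phase and maps the steps bijectively onto the cells.
\item[(b)] Suppose $\varphi$ is unsatisfiable. Take any list of $\nu\ge0$ plans, with repetitions allowed. For a cell $\kappa$, let $\nu_\kappa$ count the pairs of a plan in the list and a step that it maps to $\kappa$. Then for every $a\ge1$ that is a multiple of $1/8$,
\[
\frac1N\sum_\kappa f_a(\nu_\kappa)\ \ge\ f_{a+1/8}(\nu)-\delta a^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\Lambda$ satisfy all edges, and assign site $\Lambda(v)-i$ to every round of phase $(v,i)$. Fix a site $x$ and a copy $\rho$. For each $v$, exactly one round of the form $(v,i,\rho)$ is assigned to $x$, and its steps are mapped bijectively onto $\{x\}\times\{\rho\}\times S(v,\Lambda(v))$. These sets partition the cells with site $x$ and copy $\rho$.

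(b) Fix $x$ and $\rho$, and let $M(v,\ell)$ be the number of plans in the list that assign site $x$ to round $(v,\ell-x,\rho)$. Then
\[
\nu_{(x,\rho,u)}=\sum_{(v,\ell):\,u\in S(v,\ell)}M(v,\ell).
\]
Let $\bar\nu_{x,\rho}$ be the average of this quantity over $u\in U$. By Lemma~\ref{lem:aux} below, the average of $f_a(\nu_{(x,\rho,u)})$ over $u$ is at least $f_{a+1/8}(\bar\nu_{x,\rho})-\delta a^2$. Since there are as many steps as cells, the numbers $\bar\nu_{x,\rho}$ average to $\nu$. The claim follows from the convexity of $f_{a+1/8}$.
\end{proof}

\subsection{The reduction with $h$ levels}\label{sec:many}

We now prove Theorem~\ref{thm:gap}.

\paragraph{Construction.}
Define integers by $Y_0=1$, $T_0=2Q$, and for $0\le j<h$,
\[
G_j=5hm|U|T_j,\qquad Y_{j+1}=NY_j+RG_j,\qquad T_{j+1}=N(T_j+2|U|Y_j)+R|V|Y_{j+1}.
\]

A \emph{region} of level $j$ is a set of points that occupies $Y_j$ consecutive rows of the integer grid. A region of level $0$ is a street $\{(0,y),(1,y),\ldots,(Q-1,y)\}$. A region $X$ of level $j+1$ consists of one level-$j$ region $X_\kappa$ for each cell $\kappa$. They are stacked vertically, site by site, and within a site copy by copy. Every site is followed by $G_j$ empty rows. A region of level $j$ thus contains $QN^j$ points.

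A \emph{window} of level $j$ is a time interval of length $T_j$. A window $I$ of level $j+1$ contains one level-$j$ window $I_\tau$ for each step $\tau$, in the order of the steps. Every $I_\tau$ is preceded by a pause of length $2|U|Y_j$, and every phase is preceded by an additional pause of length $Y_{j+1}$.

Start from the level-$h$ window $[0,T_h]$ and the level-$h$ region on rows $0,\ldots,Y_h-1$, and let $s=(0,0)$. We define a tree of \emph{legal pairs}, each made of a window and a region of the same level. Its root is the pair of level $h$. The children of a legal pair $(I,X)$ of positive level are all the pairs $(I_\tau,X_\kappa)$ such that $\tau$ points to $\kappa$.

For every legal pair $(I,X)$ of level $j\in\{0,\ldots,h-1\}$ and every point $p\in X$, create a request at $p$ with window $I$. We call it a request of level $j$. Finally, let
\[
W=hQN^h .
\]

The pauses and the empty rows cost only a constant factor in total. Precisely, for $0\le j\le h$,
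\begin{equation}\label{eq:size}
Y_j\le2N^j,\qquad 2QN^j\le T_j\le4QN^j,\qquad\text{and hence}\qquad 2|U|Y_j\le T_j .
\end{equation}
The lower bound on $T_j$ is immediate. For the upper bounds, put $y_j=Y_j/N^j$ and $t_j=T_j/N^j$. We show by induction that $y_j\le1+j/h$ and $t_j\le2Q(1+j/h)$. This holds for $j=0$, and for $j<h$,
\begin{align*}
y_{j+1}&=y_j+5hm\,t_j/L\ \le\ y_j+20hmQ/L\ =\ y_j+1/h,\\
t_{j+1}&=t_j+2|U|y_j+R|V|y_{j+1}\ \le\ t_j+6R|U|\ =\ t_j+2Q/h .
\end{align*}

\paragraph{Correctness for satisfiable formulas.}
Take the plan of Lemma~\ref{lem:level}(a). We define recursively how a unit-speed vehicle \emph{performs} a legal pair $(I,X)$. At both ends of $I$, it will be on the $y$-axis in one of the rows occupied by $X$.

At level $0$, the vehicle moves distance $Q$ to the right and returns. At level $j+1$, it performs $(I_\tau,X_\kappa)$ for each step $\tau$ in turn, where $\kappa$ is the image of $\tau$ under the plan. The pauses suffice for moving along the $y$-axis between these regions. Indeed, the pause before a phase allows a move between any two rows of $X$. Within a phase the site is fixed, and consecutive steps use the same copy or adjacent copies, so the distance is at most $2|U|Y_j$.

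The plan is a bijection, so by induction, performing $(I,X)$ visits every point of $X$ during $I$. When the vehicle performs the root pair, it performs one legal pair for each of the $N^{h-j}$ windows of level $j$, and serves all $QN^j$ requests of that pair. Summing over $j=0,\ldots,h-1$ gives $\OPT\ge W$.

\paragraph{Correctness for unsatisfiable formulas.}
Fix a route $\pi$ of speed $\sigma\le h$, and write $\hat I$ for the $m$-stretch of a window $I$. Call a legal pair $(I,X)$ \emph{touched} if $\pi$ visits a point of $X$ during $\hat I$. Since $\hat I_\tau\subseteq\hat I$, the parent of a touched pair is touched. We first show that the touched pairs are governed by plans.

\begin{lemma}\label{lem:select}
One can attach a plan to every legal pair of positive level so that the following holds. Call the root pair \emph{selected}, and call a child $(I_\tau,X_\kappa)$ of a selected pair selected if the plan of the parent maps $\tau$ to $\kappa$. Then every window belongs to exactly one selected pair, and every touched pair is selected.
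\end{lemma}

\begin{proof}
Let $(I,X)$ be a legal pair of level $j+1$, and consider one round. It has at most $|U|$ steps. By~\eqref{eq:size}, the stretched windows of these steps all lie in a time interval of length at most
\[
|U|(T_j+2|U|Y_j)+2mT_j\ \le\ 4m|U|T_j\ <\ G_j/\sigma .
\]
Points in different sites of $X$ are at distance more than $G_j$. Hence all touched children of $(I,X)$ whose step is in this round use the same site. Assign that site to the round, or an arbitrary site if there are no such children. Both assertions now follow by induction from the root.
\end{proof}

The next lemma shows that the selected pairs cover less and less of a region as we descend.

\begin{lemma}\label{lem:decay}
Let $1\le g\le j\le h$ be integers, and let $(I,X)$ be a selected pair of level $j$. At most $(17/g)\,QN^j$ points of $X$ lie in the region of a selected descendant of $(I,X)$ of level $j-g$.
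\end{lemma}

\begin{proof}
For a region $X'\subseteq X$, let $\nu(X')$ be the number of selected pairs with region $X'$ in the subtree rooted at $(I,X)$. Then $\nu(X)=1$. If $X'$ has positive level, apply Lemma~\ref{lem:level}(b) to the plans of these $\nu(X')$ pairs. The number $\nu_\kappa$ in that lemma is exactly $\nu(X'_\kappa)$, so
\[
\frac1N\sum_\kappa f_a\big(\nu(X'_\kappa)\big)\ \ge\ f_{a+1/8}\big(\nu(X')\big)-\delta a^2 .
\]
For $0\le r\le g$, let $\Phi_r$ be the average of $f_{1+r/8}(\nu(X'))$ over all regions $X'\subseteq X$ of level $j-g+r$. For $r<g$ we have $1+r/8\le g$, and thus $\Phi_r\ge\Phi_{r+1}-\delta g^2$. Since $\delta\le g^{-4}$,
\[
\Phi_0\ \ge\ f_{1+g/8}(1)-\delta g^3\ \ge\ 1-\frac{2}{1+g/8}-\frac1g\ \ge\ 1-\frac{17}g .
\]
Finally, $\Phi_0$ is the fraction of regions $X'\subseteq X$ of level $j-g$ with $\nu(X')=0$, and all these regions have the same number of points.
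\end{proof}

We also need to control how many requests a single visit can serve.

\begin{lemma}\label{lem:chain}
For every time $t$, point $p$ and level $j$, at most one legal pair $(I,X)$ of level $j$ has $t\in\hat I$ and $p\in X$.
\end{lemma}

\begin{proof}
We use downward induction on $j$, the case $j=h$ being trivial. Suppose two distinct pairs of level $j$ have this property. Their parents have it too, and so they coincide. Both regions contain $p$, so the two pairs come from distinct steps that point to the same cell.

These steps have the same copy index $\rho$. They are not in the same round, because the steps of a round point to distinct cells. Hence they are in the $\rho$-th rounds of different phases, and at least $L-1$ whole rounds lie between them. Their windows are therefore at distance at least $(L-1)T_j>2mT_j$, so their stretches are disjoint, a contradiction.
\end{proof}

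We can now count the requests that $\pi$ serves within their stretched windows. These windows have integer endpoints, and they end by time $T_h+mT_{h-1}\le2T_h$. For every served request, at point $p$ with window $I$, fix an interval $J=[t,t+1]\subseteq\hat I\cap[0,2T_h]$, with $t$ an integer, during which $\pi$ visits $p$. Call $(J,p)$ the \emph{visit} of the request. Distinct points are at distance at least $1$, so $\pi$ visits at most $\sigma+1\le2\sigma$ of them during each $J$. By~\eqref{eq:size}, the number of visits is at most
\[
2T_h\cdot2\sigma\ \le\ 16\sigma QN^h .
\]

For a visit $(J,p)$, consider the legal pairs $(I,X)$ with $J\subseteq\hat I$ and $p\in X$. This family is closed under taking parents. By Lemma~\ref{lem:chain}, it is a path from the root of the tree down to some level $b(J,p)$. All pairs on this path are touched, and hence selected.

Let $g=\lceil\sqrt{h/\sigma}\,\rceil$, so that $g\le h$ and $g\le2\sqrt{h/\sigma}$. Call a served request of level $j$ \emph{shallow} if its visit satisfies $j<b(J,p)+g$, and \emph{deep} otherwise.

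A request is determined by its legal pair and its point. Each visit therefore accounts for at most $g$ shallow requests, and there are at most $16\sigma g\,QN^h$ shallow requests in total.

Now consider a deep request of level $j$, at point $p$ and with legal pair $(I,X)$. Then $(I,X)$ is selected, and the path of its visit contains a selected descendant of level $j-g$ whose region contains $p$. By Lemma~\ref{lem:decay}, each of the $N^{h-j}$ selected pairs of level $j$ accounts for at most $(17/g)QN^j$ deep requests. Summing over the levels, there are at most $(17h/g)QN^h$ deep requests.

Altogether, the number of served requests is at most
\[
\Big(\frac{16\sigma g}{h}+\frac{17}{g}\Big)W\ \le\ (32+17)\sqrt{\sigma/h}\cdot W .
\]

\paragraph{Running time.}
We have $|U|\le4R|E|$, so $R$, $Q$ and $N$ are all at most $m^{O(\log h)}$. There are $(NR)^{h-j}$ legal pairs of level $j$, each with $QN^j$ requests. Hence $2^h\le W\le n\le hQ(NR)^h\le m^{O(h\log h)}$. By~\eqref{eq:size}, all coordinates and times are at most $4QN^h\le4n$. The requests can be listed in time polynomial in $n$. Apart from the lemma below, this completes the proof of Theorem~\ref{thm:gap}. \qed

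\subsection{Auxiliary lemma}

It remains to prove the statement used in Lemma~\ref{lem:level}(b).

\begin{lemma}\label{lem:aux}
Suppose $\varphi$ is unsatisfiable. Let $M(v,\ell)$ be arbitrary nonnegative integers, and for $u\in U$ let $F(u)=\sum_{(v,\ell):\,u\in S(v,\ell)}M(v,\ell)$. Then for every $a\ge1$ that is a multiple of $1/8$, and for $u$ uniform in $U$,
\[
\Ex f_a(F(u))\ \ge\ f_{a+1/8}(\Ex F(u))-\delta a^2 .
\]
\end{lemma}

\begin{proof}
Write $k_v=\sum_\ell M(v,\ell)$. For an edge $e=(v_1,v_2)$, define
\[
\mu_e=\frac{k_{v_1}+k_{v_2}}2,\qquad
p_\ell=\sum_{\ell':\,\psi_e(\ell')=\ell}M(v_1,\ell'),\qquad q_\ell=M(v_2,\ell).
\]
Then $F(e,z)=\mu_e+D(z)$, where $D(z)=\frac12\sum_\ell(p_\ell-q_\ell)(-1)^{z(\ell)}$. For uniform $z\in\mathcal A$, the variable $D$ is symmetric about $0$, and pairwise independence gives $\Ex D^2=\frac14\sum_\ell(p_\ell-q_\ell)^2$.

Call $e$ \emph{matched} if $\mu_e\le a$ and $p_\ell q_\ell>0$ for some $\ell$. Label each vertex $v$ independently, choosing $\ell$ with probability $M(v,\ell)/k_v$, or arbitrarily if $k_v=0$. A matched edge is satisfied with probability at least $1/(k_{v_1}k_{v_2})\ge1/\mu_e^2\ge1/a^2$. Hence at most a $\delta a^2$-fraction of the edges are matched.

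We claim that every unmatched edge satisfies
\begin{equation}\label{eq:edge}
\Ex_z f_a(F(e,z))\ \ge\ f_{a+1/8}(\mu_e).
\end{equation}
If $\mu_e>a$, then $\mu_e\ge a+1/8$, because both numbers are multiples of $1/8$. The right-hand side is then $0$.

Otherwise $p_\ell q_\ell=0$ for all $\ell$. Since these are integers,
\[
\Ex D^2=\tfrac14\sum_\ell(p_\ell^2+q_\ell^2)\ \ge\ \tfrac14\sum_\ell(p_\ell+q_\ell)=\mu_e/2 .
\]
For $y\ge0$ and real $x$, we have
\[
\tfrac12\big[(y-x)_+^2+(y+x)_+^2\big]\ \ge\ y^2+x^2/2 .
\]
Indeed, the left-hand side equals $y^2+x^2$ if $|x|\le y$, and equals $y^2/2+y|x|+x^2/2$ otherwise. Apply this with $y=1-\mu_e/a$ and $x=D/a$. By the symmetry of $D$,
\[
\Ex_z f_a(F(e,z))\ \ge\ f_a(\mu_e)+\frac{\Ex D^2}{2a^2}\ \ge\ f_a(\mu_e)+\frac{\mu_e}{4a^2}.
\]
The derivative of $f_{a'}(\mu_e)$ with respect to $a'$ is at most $2\mu_e/a^2$ for all $a'\ge a$. The last expression is therefore at least $f_{a+1/8}(\mu_e)$, which proves~\eqref{eq:edge}.

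On a matched edge, \eqref{eq:edge} fails by at most $1$. The lemma follows by averaging over $e$, using the convexity of $f_{a+1/8}$ and the identity $\Ex_e\mu_e=\Ex F(u)$.
\end{proof}

\section{Hardness of approximation}\label{sec:hard}

The three parts of Theorem~\ref{thm:main} correspond to three choices of $h$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Run an $(\alpha,\sigma)$-approximation algorithm on the instance of Theorem~\ref{thm:gap}, and suppose that
\begin{equation}\label{eq:h}
h>49^2\alpha^2\sigma\qquad\text{and}\qquad\log n\le m .
\end{equation}
If $\varphi$ is satisfiable, the algorithm serves at least $W/\alpha$ requests. Otherwise it serves at most $49\sqrt{\sigma/h}\cdot W<W/\alpha$, even with windows stretched by $\log n$. It thus decides $\varphi$. We verify~\eqref{eq:h} for large $m$, using $h\le\log n=O(h\log h\log m)$.

For (i), let $h$ be a constant larger than $49^2\alpha^2\sigma$. Then $n=m^{O(1)}$, and the reduction takes polynomial time.

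For (ii), let $\beta=4/\eps$ and $h=\lceil\log^\beta m\rceil$. Then $\log n=O(h^{1+2/\beta})$, so $\log^{1-\eps}n=o(h)$. Also $n$ is quasi-polynomial in $m$, so 3SAT would have a quasi-polynomial-time algorithm.

For (iii), let $h=\lceil\sqrt m\,\rceil$. Then $\log n\le C\sqrt m\log^2m$ for an absolute constant $C$, and $\log\log n\ge\frac12\log m$. Hence $c\log n/(\log\log n)^2\le4cC\sqrt m$, which is smaller than $h/49^2$ if $c$ is small enough. We would then solve 3SAT in time $2^{O(\sqrt m\log^2m)}$, contradicting ETH.
\end{proof}

\paragraph{Other norms and distinct points.}
The route for a satisfiable formula moves along grid lines, and the analysis of unsatisfiable formulas uses only lower bounds on $\ell_\infty$-distances. The theorem therefore holds for all $\ell_p$-norms and for grid graphs.

To make the points distinct, move the requests at each point $p$ to distinct positions on the segment from $p$ to $p+(1/2,0)$. The route for a satisfiable formula passes through all of them. In the other direction, regard a visit to this segment as a visit to $p$. The segments are at distance at least $1/2$ from each other, so at most $2\sigma+1\le3\sigma$ of them are visited per unit of time. The only effect is that the constant $49$ becomes $65$.

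\section{An algorithm with logarithmic speed}\label{sec:alg}

We now prove Theorem~\ref{thm:alg}. As in earlier work~\cite{BBCM04,FW12}, we trim each window to a canonical interval. We then serve all requests with the same trimmed window in one short burst. The bursts are placed by a heavy-light rule, which keeps the speed independent of the ratio between window lengths.

\begin{lemma}\label{lem:alg}
Given an instance in a metric space and an integer $k\ge1$, one can compute, in time polynomial in the input size and in $k$, a route of speed $168k$ that serves at least $q\big(1-3q\log n/k\big)\OPT$ requests, simultaneously for all $q\in[0,1]$.
\end{lemma}

Theorem~\ref{thm:alg} follows. For its first part, take $k=\lceil3\eps^{-1}\log n\rceil$ and $q=1$. For the second, take $k=\lfloor\sigma/168\rfloor$ and $q=k/(6\log n)$.

\begin{proof}
Write $\operatorname{dist}$ for the metric. The \emph{core} of a request is a longest dyadic interval $[a2^j,(a+1)2^j]$, with $a,j\in\Z$, contained in its window. A window with core $I$ has length less than $4|I|$. All windows with core $I$ therefore lie in the interval of length $7|I|$ concentric with $I$.

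The \emph{light half} of a core is the half that contains fewer cores, with ties broken arbitrarily. A core lies in the light half of at most $\log n$ other cores, because the number of contained cores at least doubles from one of these to the next.

\paragraph{Algorithm.}
For every core $I$ and every point $p$ of a request with core $I$, compute a closed tour $\Gamma(I,p)$ from $p$ as follows. Run the rooted $k$-MST approximation, with root $p$, on the requests with core $I$, for every target size. Keep the largest returned tree of length at most $14|I|$, and double its edges. The tour has length at most $28|I|$. It visits at least as many requests with core $I$ as any path of length $7|I|$ through $p$.

Try each offset $i\in\{0,\ldots,k-1\}$. Divide the light half of every core $I$ into $k$ equal parts, numbered from $0$, and call part $i$ the \emph{block} of $I$. Let $[b_I,e_I]$ be the middle third of the block. Its length is $|I|/(6k)$, which suffices to traverse $\Gamma(I,p)$ at speed $168k$.

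Build a directed graph whose vertices are the pairs $(I,p)$, weighted by the number of requests with core $I$ on $\Gamma(I,p)$, together with a source of weight zero. Add an arc from the source to $(I,p)$ if $\operatorname{dist}(s,p)\le168k\,b_I$. Add an arc from $(I,p)$ to $(I',p')$ if
\[
e_I<b_{I'}\qquad\text{and}\qquad\operatorname{dist}(p,p')\le168k\,(b_{I'}-e_I).
\]
The graph is acyclic, and a path in it uses each core at most once. Every path from the source thus gives a route of speed $168k$ that serves at least its weight in distinct requests. Return the heaviest such path over all offsets.

\paragraph{Correctness.}
Fix an optimal unit-speed route, and let $w_I$ be the number of requests with core $I$ that it serves. If $w_I>0$, choose one of them, served at point $p_I$ and time $t_I$. These $w_I$ requests lie on a path of length at most $7|I|$ through $p_I$, so the vertex $(I,p_I)$ has weight at least $w_I$. Also, $t_I$ is within $4|I|$ of every time in $I$.

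Take any family of cores with $w_I>0$ whose blocks have disjoint interiors. We claim that the vertices $(I,p_I)$, in order of time, form a path from the source. For consecutive cores $I,I'$, the time $\Delta=b_{I'}-e_I$ is at least $(|I|+|I'|)/(6k)$. Hence
\[
\operatorname{dist}(p_I,p_{I'})\le|t_I-t_{I'}|\le\Delta+4|I|+4|I'|\le(1+24k)\Delta .
\]
Similarly, $\operatorname{dist}(s,p_I)\le t_I\le b_I+4|I|\le(1+24k)b_I$. This proves the claim.

To find a heavy family, choose the offset $i$ uniformly at random, and mark each core independently with probability $q$. Keep a marked core if the interior of its block does not meet the block of any longer marked core. The kept blocks have disjoint interiors.

The block of $I$ can conflict in this way with that of a longer core $I'$ only if $I$ lies in the light half of $I'$. Write the two blocks as $[a+i\ell,a+(i+1)\ell]$ and $[a'+i\ell',a'+(i+1)\ell']$, where $\ell\le\ell'/2$. Their interiors meet only if
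\[
a-a'-\ell'\ <\ i(\ell'-\ell)\ <\ a-a'+\ell .
\]
Since $\ell+\ell'\le3(\ell'-\ell)$, this holds for at most three values of $i$. There are at most $\log n$ candidates for $I'$, so $I$ is kept with probability at least $q(1-3q\log n/k)$. As $\sum_Iw_I=\OPT$, for some offset the graph has a path of the required weight.

\paragraph{Running time.}
There are at most $n$ cores and at most $n$ pairs $(I,p)$. We make $O(n^2)$ calls to the $k$-MST algorithm, and solve $k$ heaviest-path problems in acyclic graphs with at most $n+1$ vertices.
\end{proof}

\end{document}
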